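\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Pb}{\mathbb P}
\newcommand{\Eb}{\mathbb E}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Rc}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\Bot}{\mathrm{Bot}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ol}{\overline}

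\begin{document}
\title{Convergence in natural parametrization of\\ random walk loop soup frontiers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for every intensity $\theta\in(0,1/2]$, the frontiers of the outermost clusters of the planar random walk loop soup converge in natural parametrization to the conformal loop ensemble. This covers $\mathrm{CLE}_\kappa$ for all $\kappa\in(8/3,4]$ and, at the critical intensity, the sign clusters of the Gaussian free field on the cable graph. The main step is the convergence of the renormalized occupation measure of a frontier to the Minkowski content.
\end{abstract}

\section{Introduction}

The \emph{frontier} of a bounded planar set is the boundary of the unbounded component of its complement. The frontier of Brownian motion is a curve of $\mathrm{SLE}_{8/3}$ type \cite{LSW03}, and it is the endpoint of a one-parameter family. Indeed, Sheffield and Werner \cite{SW12} showed that the frontiers of the outermost clusters of the Brownian loop soup \cite{LW04} of intensity $\theta\in(0,1/2]$ form the conformal loop ensemble $\mathrm{CLE}_\kappa$, where $\kappa$ increases with $\theta$ from $8/3$ to $4$. The lattice counterpart is the random walk loop soup \cite{LT07}. Van de Brug, Camia and Lis \cite{BCL16} proved that its frontiers converge to CLE in the Hausdorff metric when microscopic loops are discarded, and Lupu \cite{L19} removed this cutoff.

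Hausdorff convergence carries no information on the number of steps of a lattice curve. That information is contained in convergence under \emph{natural parametrization}, where the lattice curve runs at constant speed and the limit is parametrized by Minkowski content. Such convergence is known for loop-erased random walk ($\kappa=2$) \cite{LV21} and for critical percolation ($\kappa=6$) \cite{GPS13,HLS22}. A recent preprint \cite{O26} treats the occupation measures of critical FK interfaces ($4<\kappa\le6$). The closest work to ours is that of Gao, Li, Liu, Liu and Shiraishi \cite{GLLLS25}, who settled the case of the frontier of a single random walk ($\kappa=8/3$). Their proof couples the walk with a Brownian motion and uses sharp non-disconnection estimates.

In this paper we treat the whole range $\kappa\in(8/3,4]$, including the critical intensity. The frontier of a cluster is built from loops of all sizes down to the lattice spacing, and we do not try to compare it quantitatively with its continuum analogue. We compare its length with the area of its own neighborhood instead. Sections~\ref{sec:np} and~\ref{sec:om} contain the statements.

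\subsection{Convergence under natural parametrization}\label{sec:np}

Fix $\theta\in(0,1/2]$, and define $\kappa\in(8/3,4]$ and $d\in(4/3,3/2]$ by
\[
2\theta=\frac{(3\kappa-8)(6-\kappa)}{2\kappa},\qquad d=1+\frac\kappa8 .
\]
Give mass $4^{-n}/n$ to each rooted oriented nearest-neighbor loop of $n\ge2$ steps in $\Zb^2$, and let $\mu$ be the induced measure on unrooted loops. We consider two models. The \emph{lattice model} is the Poisson process of intensity $\theta\mu$. The \emph{cable model} is the loop soup of intensity $\theta$ on the cable graph of $\Zb^2$ \cite{L16}. In both, an edge is \emph{open} if the loops cover it, and a \emph{cluster} is a connected component of open edges. A cluster is \emph{outermost} if no other cluster surrounds it. Its frontier, traced counterclockwise, is a closed lattice path, which uses an edge twice if both sides of the edge are exposed.

Let $D$ be a bounded Jordan domain with piecewise $C^1$ boundary, and let $N\ge1$ be real. Keep the loops contained in $ND$, and let $\Gamma_N$ be the collection of frontiers of the outermost clusters, scaled by $1/N$. Let $\Gamma$ be a non-nested $\mathrm{CLE}_\kappa$ in $D$. Each $\gamma\in\Gamma$ carries the Minkowski content measure
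\begin{equation}\label{eq:mink}
\nu_\gamma:=\lim_{\eps\to0}\eps^{d-2}\,\one\{\dist(z,\gamma)\le\eps\}\,dz ,
\end{equation}
and we run $\gamma$ counterclockwise so that the time spent on an arc is its $\nu_\gamma$-mass. For two parametrized loops, set
\[
\rho(\gamma,\gamma'):=\inf\Big[\sup_t|\phi(t)-t|+\sup_t|\gamma'(\phi(t))-\gamma(t)|\Big],
\]
where the infimum runs over the choices of roots and over increasing bijections $\phi$ between the two time intervals. The distance between two collections of loops is the infimum of those $\delta$ for which there is a partial matching such that matched loops are within $\rho$-distance $\delta$, and unmatched loops have diameter and duration at most $\delta$.

\begin{thm}\label{thm:np}
For each $\theta\in(0,1/2]$ and each of the two models, there are deterministic numbers $a_N$, not depending on $D$, with the following property. If each edge is traversed in time $1/a_N$, then $\Gamma_N$ converges in law to $\Gamma$ for the above distance. Moreover, $a_{tN}/a_N\to t^{1+\kappa/8}$ for every $t>0$.
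\end{thm}

For $\theta=1/2$, the clusters of the cable model are the sign clusters of the Gaussian free field on the cable graph \cite{L16}, with partially covered edges removed. This gives the following.

\begin{coro}
The frontiers of the outermost sign clusters of the zero-boundary Gaussian free field on the cable graph converge to $\mathrm{CLE}_4$ in natural parametrization.
\end{coro}

Theorem~\ref{thm:np} determines $a_N$ as $N^d$ times a slowly varying factor. We do not prove that this factor converges.

\subsection{Convergence of occupation measure}\label{sec:om}

For $w\in D$, let $\gamma_N^w$ and $\gamma^w$ be the loops of $\Gamma_N$ and $\Gamma$ that surround $w$. (On the lattice, $Nw$ is replaced by a nearest face center.) Write $\nu^w=\nu_{\gamma^w}$, and let $\nu_N^w$ be the measure that puts mass $1/a_N$ at the starting point of each step of $\gamma^w_N$. Let $\pi(N)$ be the two-arm probability from an edge to distance $N$, defined in Section~\ref{sec:notation}.

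\begin{thm}\label{thm:om}
Under any coupling in which $\gamma_N^w\to\gamma^w$ in probability in the Hausdorff metric, $\nu_N^w\to\nu^w$ weakly in probability. Moreover, $a_N\asymp N^2\pi(N)$, and $\pi(N)=N^{\kappa/8-1+o(1)}$.
\end{thm}

The proof is based on \emph{bottlenecks}. These are annuli that are crossed only by a chain of two loops of prescribed shape, so that the inside and the outside decouple exactly. We show that two independent soups, one conditioned to have a frontier through a given edge and the other to have a frontier through a given disk, have a bottleneck at a common scale with high probability. Exchanging the two insides at the first such scale writes the difference between length and area as a sum of centered, mostly orthogonal terms.

The approximation of a counting measure by a mesoscopic count goes back to \cite{GPS13}, and the passage from measures to parametrized curves follows the plan of \cite{HLS22,GLLLS25}. Decoupling at special scales and the induction in Proposition~\ref{prop:one} originate in Kesten's work on percolation \cite{K86,K87}. The auxiliary randomness in Definition~\ref{def:bot} is a form of Nummelin splitting \cite{N78}. Separation lemmas and arm estimates for the random walk loop soup were obtained by Gao, Nolin and Qian \cite{GNQ24}. We need a version that is uniform in boundary conditions, and we prove it directly.

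\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes notation and states the results that we quote. Section~\ref{sec:bot} introduces bottlenecks, and Section~\ref{sec:moment} derives moment estimates from them. Theorem~\ref{thm:om} is proved in Section~\ref{sec:occ}, and Theorem~\ref{thm:np} in Section~\ref{sec:conv}. The two appendices prove the surgery estimate, Proposition~\ref{prop:surgery}.

\section{Notation and Preliminaries}\label{sec:prelim}

\subsection{Notation}\label{sec:notation}

\paragraph{Conventions.} Positive constants $c,C$ may depend on $\theta$ and on the model. The symbols $\lesssim$ and $\asymp$ denote bounds up to such constants, and subscripts indicate further dependence. We identify $\Rb^2$ with $\mathbb C$. Disks and the neighborhoods in \eqref{eq:mink} are Euclidean. All other distances and diameters refer to the sup norm $\|\cdot\|$. We write
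\[
B_R(z)=\{y:\|y-z\|<R\},\qquad B_R=B_R(0),\qquad \Ac(a,b)=\{y:a<\|y\|<b\}.
\]
The \emph{soup in $U$} consists of the loops contained in the bounded open set $U$.

\paragraph{Paths.} A path is \emph{open in} a family of loops if finitely many loops of the family cover it. A curve is \emph{vacant} if it meets no loop. By planar duality, for integer $R$, a face center is joined to $\partial B_R$ by a vacant curve if and only if no open circuit in $\ol B_R$ surrounds it.

The cable model is obtained from the lattice model as follows \cite{L16}. Each step of each loop is independently decorated with initial segments of the edges at its starting vertex, and an independent family of loops that visit at most one vertex is added. Whenever we cut or resample paths, decorations stay with their steps. They change distances by at most $2$, and the proofs below apply to both models.

\paragraph{Arm events.} A \emph{source} $\sigma$ is of one of two kinds.
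\begin{itemize}
\item A directed edge $e$ starting at $0$. Its only face is the face on its right. An \emph{arm} from $e$ is an open path that begins with $e$.
\item A disk centered at $0$. Its faces are those with a corner in the disk. An arm is an open path that begins at a vertex of the disk.
\end{itemize}
Rounding $R$ to an integer, let $A_\sigma(R)$ be the event that $\sigma$ has an arm to $\partial B_R$ and that some face of $\sigma$ is surrounded by no open circuit in $\ol B_R$. Its translate by $z\in\Zb^2$ is $A_\sigma(z,R)$. We call the soup in $B_{2N}$ the \emph{reference soup}, and for this soup we set
\[
p_\sigma(N):=\Pb(A_\sigma(N)),\qquad \pi(N):=p_e(N).
\]
By symmetry, $\pi(N)$ does not depend on the direction of $e$. We put $\pi(t)=1$ for $t<1$. When $\eps$ and $N$ are given, $\Delta$ denotes the disk source of radius $\eps N$.

For the soup in $ND$ and a point $w\in D$, let $E_\sigma(z)$ be the event that $z+\sigma$ has an arm within the outermost cluster around $Nw$, and that some face of $z+\sigma$ is surrounded by no open circuit at all. Thus $E_e(z)$ says that $z+e$ is a step of $N\gamma^w_N$. The event $E_\Delta(z)$ holds if the Euclidean distance from $z$ to $N\gamma_N^w$ is at most $\eps N-2$, and fails if it exceeds $\eps N+2$. If $z/N$ is at distance at least $3b$ from $\{w\}\cup\partial D$ and $\eps$ is small, then
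\begin{equation}\label{eq:EA}
E_\sigma(z)\subseteq A_\sigma(z,bN),\qquad \sigma\in\{e,\Delta\}.
\end{equation}

\subsection{Preliminaries}

\paragraph{The continuum limit.} The next two theorems are all that we use about the limit.

\begin{thm}[\cite{L19}]\label{thm:lupu}
In both models, for any $w_1,\dots,w_k\in D$, the loops $(\gamma_N^{w_i})_{i\le k}$ converge jointly in law to $(\gamma^{w_i})_{i\le k}$ in the Hausdorff metric.
\end{thm}

\begin{thm}[\cite{SW12,LR15,Z21}]\label{thm:cle}
Almost surely, the loops of $\Gamma$ are disjoint Jordan curves in $D$, only finitely many of them exceed any given diameter, and one of them surrounds a given point $w$. For each loop $\gamma$, the weak limit \eqref{eq:mink} exists and is a finite non-atomic measure with support $\gamma$.
\end{thm}

The last assertion is the theorem of Lawler and Rezaei \cite{LR15} for $\mathrm{SLE}_\kappa$. It applies because CLE loops are locally conformal images of $\mathrm{SLE}_\kappa$ curves; see \cite{Z21} for the formulation in terms of measures and for conformal covariance.

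\paragraph{Macroscopic loops.} We use the Harnack inequality and the usual Green's function bounds for simple random walk \cite{LL10}. We also use that, in a region of diameter $O(r)$, the loops of diameter greater than $\eta r$ converge after scaling by $1/r$ to a finite Poisson collection of Brownian loops \cite{LT07}. In particular their total mass is bounded for fixed $\eta$, and the loops that follow a given closed polygon of size $r$ to within $\eta r$ have mass bounded below.

\paragraph{Spatial Markov property.} Fix a set $Z$ of vertices and a class $\mathcal E$ of \emph{excursions} from $Z$, that is, paths whose two ends, and no other vertices, lie in $Z$. The loops with a subpath in $\mathcal E$ are independent of the others. They can be described by their excursions $e_1,\dots,e_n\in\mathcal E$, a permutation $\tau$, and paths $\omega_i$ from the end of $e_i$ to the start of $e_{\tau(i)}$ that have no subpath in $\mathcal E$. If the excursions are labeled uniformly at random, the exponential formula shows that these data have probability proportional to
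\begin{equation}\label{eq:perm}
\frac1{n!}\,\theta^{\#\{\text{cycles of }\tau\}}\prod_{i=1}^n4^{-|e_i|-|\omega_i|};
\end{equation}
see \cite{W16} for such descriptions.

For integer $R$, remove the loops contained in $B_R$ and the excursions of the other loops into $B_R$. Let $\Gc_R$ be generated by the multiset of loops and paths that remain. These $\sigma$-fields decrease in $R$. By \eqref{eq:perm}, given $\Gc_R$ and the pairs of endpoints of the removed excursions, the removed configuration is a soup in $B_R$ together with independent random walk excursions with these endpoints.

\paragraph{Small loops and the boundary.}

\begin{lemma}\label{lem:small}
Let $Q$ be a polygonal Jordan domain, $K\subset Q$ compact and $\alpha>0$. The probability of each of the following events tends to $0$ as $N\to\infty$ and then $\eta\to0$.
\begin{itemize}
\item[(i)] An open path of the soup in $NQ$ joins $NK$ to the $\eta N$-neighborhood of $N\partial Q$.
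\item[(ii)] The loops of diameter at most $\eta N$ form an open path in $B_N$ of diameter at least $\alpha N$.
\item[(iii)] An open path of the soup in $NQ$, of diameter at least $\alpha N$, comes within $\eta N$ of $N\partial Q$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Take $w\in K$. With probability bounded below, some loop surrounds $NK$ and stays at distance at least $cN$ from $N\partial Q$. By the Harris inequality for Poisson processes, this remains true conditionally on the event in (i). For small $\eta$ the loop meets the path, and then $\gamma_N^w$ comes within $\eta$ of $\partial Q$. By Theorems~\ref{thm:lupu} and~\ref{thm:cle}, the probability of this tends to $0$.

(ii) Cover $B_1$ by finitely many closed squares $K$ of radius $\alpha/10$, and let $Q$ be the concentric squares of radius $\alpha/5$. The path starts in some $NK$ and leaves $NQ$. Until it comes within $2\eta N$ of $N\partial Q$, it uses only loops in $NQ$. Apply (i).

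(iii) By (ii), with high probability such a path meets a loop of diameter greater than $\eta'N$, for a small fixed $\eta'$. With high probability all these loops meet $NK$, for a large compact $K\subset Q$. Apply (i).
\end{proof}

\paragraph{Planting loops.} Consider a region of diameter $O(r)$ and finitely many disjoint classes of loops of diameter $\asymp r$, each of mass bounded below. Fix $\eta>0$ and finitely many decreasing events of the remaining loops, each of probability at least $1/2$. By independence and the Harris inequality, the following has probability bounded below: there is exactly one loop in each class, all other loops have diameter at most $\eta r$, and all the decreasing events occur. We call this \emph{planting} the given loops. By Lemma~\ref{lem:small}(ii), we can always require that the other loops form no open path whose diameter exceeds a prescribed small multiple of $r$.

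\section{Bottlenecks}\label{sec:bot}

A \emph{scale} is a number $r=40^j$, $j\in\mathbb N$, larger than a suitable constant $r_0$. In this section the soup lives in any bounded open set containing $B_{40r}$. To each scale we attach an independent uniform variable $U_r\in[0,1]$.

Call a loop \emph{tiny} if its diameter is at most $\eta_0r$. Let $T_1$ be the event that the tiny loops form no open path of diameter at least $r/10$ in $\Ac(6r,10.5r)$. Define $T_2$ in the same way for $\Ac(9.5r,14r)$. By Lemma~\ref{lem:small}(ii), we can fix $\eta_0<1/100$ and $r_0$ so that $\Pb(T_1\cap T_2)\ge9/10$. Split the soup into three independent families:
\begin{itemize}
\item $M$ consists of the tiny loops that meet $\Ac(9r,11r)$;
\item $I$ consists of the other loops that are contained in $B_{10r}$;
\item $O$ consists of all the remaining loops.
\end{itemize}
Then $T_1$ depends only on $(I,M)$, and $T_2$ only on $(M,O)$.

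A \emph{stalk} is a loop in $(4r,10r)\times(-r,r)$ that meets both $\{\re y\le4.5r\}$ and $\{\re y\ge9r\}$. A \emph{neck} is a loop in $(8r,16r)\times(-2r,2r)$ that meets $\{\re y\ge15.5r\}$ and contains a top-to-bottom crossing of $[8r,9r]\times[-r,r]$. Every stalk intersects every neck.

\begin{defi}[Bottleneck]\label{def:bot}
Let $\In$ be the event that exactly one non-tiny loop of $I$ meets $\Ac(6r,14r)$, that this loop is a stalk, and that $\Pb(T_1\mid I)\ge3/4$. Let $\Out$ be the event that exactly one non-tiny loop of $O$ meets $\Ac(6r,14r)$, that this loop is a neck, and that $\Pb(T_2\mid O)\ge3/4$. There is a \emph{bottleneck at scale $r$} on the event
\[
\Bot_r:=\In\cap\Out\cap T_1\cap T_2\cap\Big\{U_r\le\frac1{2\,\Pb(T_1\cap T_2\mid I,O)}\Big\}.
\]
\end{defi}

On $\In\cap\Out$ we have $\Pb(T_1\cap T_2\mid I,O)\ge1/2$. Hence
\begin{equation}\label{eq:split}
\Pb(\Bot_r\mid I,O)=\tfrac12\,\one_{\In}(I)\,\one_{\Out}(O).
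\end{equation}
The events $\{\Pb(T_1\mid I)\ge3/4\}$ and $\{\Pb(T_2\mid O)\ge3/4\}$ are decreasing, and have probability at least $1/2$ by Markov's inequality. They can therefore be included when planting.

\begin{lemma}\label{lem:factor}
On $\Bot_r$ the following hold. They remain true if loops of $O$ other than the neck are deleted.
\begin{itemize}
\item[(i)] An open path with both ends outside $B_{16r}$ can be turned into a path open in $O$ by replacing some subpaths contained in $B_{16r}$ with paths along the neck.
\item[(ii)] Let $R\in[20r,\infty]$. A face in $B_r$ is surrounded by an open circuit in $\ol B_R$ if and only if it is surrounded by a circuit of $I$, or $0$ is surrounded by a circuit of $O$ in $\ol B_R$.
\item[(iii)] A source in $B_r$ has an arm to a point $y\notin B_{16r}$ if and only if it has an arm to the stalk in $I$ and the neck is connected to $y$ in $O$.
\item[(iv)] No frontier of a cluster makes two excursions from $\partial B_{19r}$ to $B_r$.
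\end{itemize}
\end{lemma}

\begin{proof}
Let $H$ be the union of the stalk and the neck. It is a connected subset of $\Ac(4r,16r)\cap\{\re y>4r\}$. Cut an open path at points of $H$ into parts contained in $H$ and \emph{arcs} that are open without the stalk and the neck. By $T_1\cap T_2$, an arc that meets $\ol{\Ac(7r,13r)}$ has diameter less than $r/10$. Call it short. Any other arc is either \emph{inner}, meaning that it lies in $B_{7r}$, or \emph{outer}, meaning that it lies outside $B_{13r}$. An inner arc is open in $I$ and meets $H$ only on the stalk. An outer arc is open in $O$ and meets $H$ only on the neck.

Replacing the stretches between consecutive outer arcs gives (i), and looking at the first and last arcs gives (iii). For (ii), close up each inner arc along the stalk, each outer arc along the neck and each short arc along $H$. A closed open path becomes a sum of closed paths of $I$, closed paths of $O$, and closed paths that do not wind around any point of $B_r$. Since $O$ avoids $B_{6r}$, (ii) follows by additivity of winding numbers.

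For (iv), push the frontier slightly off its cluster to obtain a vacant Jordan curve. If there were two excursions, this curve would cross $\Ac(2r,18r)$ at least four times. Each crossing has an open crossing of $\Ac(3r,17r)$ immediately on its left. The vacant crossings cut the annulus into sectors, each bordered by two of them. Hence at least two sectors contain an open crossing of $\Ac(3r,17r)$. But every such open crossing meets the connected set $H$, a contradiction.
\end{proof}

For a source $\sigma$ in $B_r$, let $\In_\sigma$ be the event that $\In$ holds, that $\sigma$ has an arm to the stalk in $I$, and that some face of $\sigma$ is surrounded by no circuit of $I$. Put
\[
s_\sigma(r):=\Pb(\In_\sigma).
\]
For the reference soup and $N\ge20r$, let $W^{\rm ref}$ be the event that, in $O$, the neck is connected to $\partial B_N$ and no circuit in $\ol B_N$ surrounds $0$. By Lemma~\ref{lem:factor} and \eqref{eq:split},
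\begin{equation}\label{eq:ref}
A_\sigma(N)\cap\Bot_r=\In_\sigma\cap W^{\rm ref}\cap\Bot_r,\qquad
\Pb(A_\sigma(N)\cap\Bot_r)=s_\sigma(r)\,u_r,
\end{equation}
where $u_r:=\frac12\Pb(\Out\cap W^{\rm ref})$ does not depend on $\sigma$.

The \emph{pieces} at scale $r$ are the loops contained in $\Ac(r,19r)$ and the excursions of the other loops into this annulus. Let $\Hc_r$ be generated by the multiset of pieces and by $U_r$. Then $\Bot_r\in\Hc_r$, and the pieces are $\Gc_r$-measurable. The next proposition says that, outside an unlikely local event, a bottleneck can be created at bounded cost without destroying the arms. It is proved in the appendices.

\begin{prop}\label{prop:surgery}
For every $q>0$ there is $C_q<\infty$ such that, for every sufficiently large scale $r$, there is an event $\Bad_r$ depending only on the pieces at scale $r$ with the following properties.
\begin{itemize}
\item[(i)] $\Pb(\Bad_r\mid\Gc_{40r})\le q$ almost surely.
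\item[(ii)] Let $\sigma$ be a source in $B_r$ and $R\ge20r$. Let $F$ belong to the $\sigma$-field generated by $\Gc_{40r}$ and all $\Hc_{r'}$ with $r'\ne r$. Then
\[
\Pb\big(A_\sigma(R)\cap F\cap\Bad_r^c\big)\le C_q\,\Pb\big(A_\sigma(R)\cap F\cap\Bot_r\big).
\]
\end{itemize}
Both statements are uniform in the set in which the soup lives.
\end{prop}

\section{Moment estimates for frontier edges and frontier disks}\label{sec:moment}

\subsection{One-point estimates}

Disk sources will always have radius at least $r_0$. Let $r_\sigma$ be the smallest scale $r$ such that $\sigma$ and its faces lie in $B_r$. For $r\ge r_\sigma$, define the arm probability under the most favorable boundary condition by
\[
p^*_\sigma(r):=\sup\ \operatorname{ess\,sup}\ \Pb\big(A_\sigma(20r)\mid\Gc_{40r}\big),
\]
where the first supremum is over soups in bounded open sets containing $B_{40r}$.

\begin{prop}\label{prop:one}
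Uniformly in $\sigma$, in scales $r\ge r_\sigma$ and in $N\in[40r,1600r]$,
\[
p^*_\sigma(r)\asymp s_\sigma(r)\asymp s_\sigma(40r)\asymp p_\sigma(N).
\]
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{eq:plant}
s_\sigma(r_\sigma)\ge c,\qquad p_\sigma(N)\ge c\,s_\sigma(r),\qquad s_\sigma(40r)\ge c_0\,s_\sigma(r).
\end{equation}
For an edge, the first bound concerns a fixed event of positive probability. For a disk, the radius is comparable to $r_\sigma$. Plant a stalk, and a loop in $B_{6r_\sigma}\cap\{\re y>0\}$ that joins the stalk to the disk. Then the faces far enough to the left in the disk are not surrounded.

For the second bound, use \eqref{eq:ref}, and plant in $O$ a neck and a loop in $\{\re y>14r\}$ that joins the neck to $\partial B_N$. For the third, work with the soup in $B_{1600r}$. Plant in $O$ a neck of scale $r$, a stalk of scale $40r$, and a loop in $B_{240r}\cap\{\re y>14r\}$ that crosses both. Then no circuit of $O$ surrounds $0$. If $\In_\sigma$ and $\Bot_r$ also hold at scale $r$, then Lemma~\ref{lem:factor} shows that $\In_\sigma$ holds at scale $40r$. Now \eqref{eq:split} gives the bound.

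Next, split $A_\sigma(20r)$ according to $\Bad_r$. We have $A_\sigma(20r)\cap\Bot_r\subseteq\In_\sigma$, and $I$ is independent of $\Gc_{40r}$. So Proposition~\ref{prop:surgery}(ii) gives
\[
\Pb(A_\sigma(20r)\cap\Bad_r^c\mid\Gc_{40r})\le C_q\,s_\sigma(r).
\]
On $\Bad_r$, use $A_\sigma(20r)\subseteq A_\sigma(r/2)$ and condition on $\Gc_r$. For large scales $r>r_\sigma$ we obtain
\[
p^*_\sigma(r)\le C_q\,s_\sigma(r)+q\,p^*_\sigma(r/40).
\]
With $q=c_0/2$, the ratio $x(r)=p^*_\sigma(r)/s_\sigma(r)$ satisfies $x(r)\le C+x(r/40)/2$. It is bounded at the first few scales by \eqref{eq:plant}, so it is bounded at all scales. Finally, $p_\sigma(N)\le p^*_\sigma(r)$, and $s_\sigma(40r)\lesssim p_\sigma(1600r)\le p_\sigma^*(r)$.
\end{proof}

In particular, $\pi(m)\asymp\pi(n)$ when $m\asymp n$. Also, if $b\in(0,1]$ is fixed and $\sigma$ lies in $B_{bN/1000}$, then for any soup in a set containing $B_{2bN}$,
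\begin{equation}\label{eq:onept}
\Pb(A_\sigma(bN))\lesssim_b p_\sigma(N).
\end{equation}

\subsection{Common bottlenecks}

Let $\Rc=\Rc(\eps,N)$ be the set of scales in $[100\eps N,\eps^{9/10}N]$. Its cardinality $J$ is of order $\log(1/\eps)$. Estimates that involve $\eps$ are understood to hold for small $\eps$ and for $N\ge N_0(\eps)$.

\begin{prop}\label{prop:common}
Let $b,b'\in(0,1]$ and $\sigma,\sigma'\in\{e,\Delta\}$. Take two independent soups in sets containing $B_{2bN}$ and $B_{2b'N}$ respectively. Let $A$ be the event that $A_\sigma(bN)$ holds in the first and $A_{\sigma'}(b'N)$ in the second. Let $\mathcal C$ be the set of $r\in\Rc$ at which both soups have a bottleneck. Then
\[
\Pb(A,\ \mathcal C=\emptyset)\lesssim_{b,b'}\eps^c\,p_\sigma(N)\,p_{\sigma'}(N).
\]
\end{prop}

\begin{proof}
Let $r_-=\min\Rc$. By Proposition~\ref{prop:one}, $p^*_\sigma(r_-/40)\le\eps^{-C_0}p_\sigma(N)$ for a constant $C_0$. Condition on $\Gc_{r_-}$, and then on $\Gc_{40r}$ for $r\in\Rc$ in increasing order. Proposition~\ref{prop:surgery}(i) gives
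\[
\Pb\big(A_\sigma(bN),\ \Bad_r\text{ holds for at least $J/4$ scales }r\in\Rc\big)\le2^Jq^{J/4}\eps^{-C_0}p_\sigma(N).
\]
Fix $q$ so small that this is at most $\eps p_\sigma(N)$. The same bound holds for the second soup. Let $\mathcal Q$ be the set of $r\in\Rc$ for which $\Bad_r$ fails in both soups. By \eqref{eq:onept}, it remains to treat the case $|\mathcal Q|\ge J/2$.

For $S\subseteq\Rc$, apply Proposition~\ref{prop:surgery}(ii) at each scale of $S$ in turn, once in each soup, with the other soup held fixed. The conditions at the other scales play the role of $F$. This yields
\[
\Pb(A,\ S\subseteq\mathcal Q,\ \mathcal C\subseteq S)\le C_q^{2|S|}\,\Pb(A,\ \mathcal C=S).
\]
Multiply by $C_q^{-2|S|}$ and sum over $S$. The events on the right are disjoint, so
\[
(1+C_q^{-2})^{J/2}\,\Pb(A,\ |\mathcal Q|\ge J/2,\ \mathcal C=\emptyset)\le\Pb(A)\lesssim_{b,b'}p_\sigma(N)\,p_{\sigma'}(N).\qedhere
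\]
\end{proof}

Taking the reference soup with $b'=1$ as the second soup, we get
\begin{equation}\label{eq:single}
\Pb\big(A_\sigma(bN),\ \text{no bottleneck at any scale of }\Rc\big)\lesssim_b\eps^c\,p_\sigma(N).
\end{equation}

\subsection{Growth and two-point estimates}

\begin{prop}\label{prop:two}
The following estimates hold.
\begin{itemize}
\item[(i)] $p_\Delta(N)\gtrsim\eps^{2-d}\ge\eps^{2/3}$.
\item[(ii)] $\pi(m)\lesssim(n/m)^{4/5}\pi(n)$ for $1\le m\le n$.
\item[(iii)] If $t,t'\le\|z-z'\|/10$ and the soup lives in a set containing $B_{2t}(z)\cup B_{2t'}(z')$, then for any edge sources $e,e'$,
\[
\Pb\big(A_e(z,t)\cap A_{e'}(z',t')\big)\lesssim\pi(t)\pi(t').
\]
\end{itemize}
\end{prop}

\begin{proof}
(i) Fix $D$, $w$ and an open set $V$, relatively compact in $D\setminus\{w\}$, such that $\Pb(\nu^w(V)>0)>0$. By Theorems~\ref{thm:lupu} and~\ref{thm:cle}, the expected number of $z\in NV$ for which $E_\Delta(z)$ holds is at least $cN^2\eps^{2-d}$. By \eqref{eq:EA} and \eqref{eq:onept}, it is at most $CN^2p_\Delta(N)$.

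(ii) By \eqref{eq:single} and \eqref{eq:ref}, $\frac12p_\Delta(N)\le\sum_{r\in\Rc}u_r$. Hence some $r\in\Rc$ has $u_r\ge c\eps^{2/3}/\log(1/\eps)$. Now apply \eqref{eq:ref} to an edge. If $\eps$ is a small enough constant, Proposition~\ref{prop:one} gives
\[
\pi(N)\ge u_r\,s_e(r)\ge\eps^{18/25}\pi(r)\ge(r/N)^{4/5}\pi(r).
\]
Thus every large $N$ admits an $r\in[\eps N,\eps^{9/10}N]$ that satisfies this inequality. Iterate, starting from $n$, until a value comparable to $m$ is reached.

(iii) Let $r$ be the largest scale with $20r\le t$. If there is none, $\pi(t)\asymp1$ and we drop the event at $z$. Otherwise condition on the translate of $\Gc_{40r}$ by $z$. The event at $z'$ is then determined, and the event at $z$ has conditional probability at most $p_e^*(r)\lesssim\pi(t)$. Argue in the same way at $z'$.
\end{proof}

Suppose that $z/N$ and $z'/N$ lie in a fixed compact set $K\subset D\setminus\{w\}$. Then (ii) and (iii) give
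\begin{equation}\label{eq:twopt}
\Pb\big(E_e(z)\cap E_{e'}(z')\big)\lesssim_K\pi(N)^2\Big(\frac{N}{1+\|z-z'\|}\Big)^{8/5}.
\end{equation}

\section{Convergence of occupation measure}\label{sec:occ}

Fix $D$, $w$ and a continuous function $\psi$ with compact support in $D\setminus\{w\}$. Constants may now depend on these. Define the normalized length and the normalized area by
\[
X_N:=\frac1{4N^2\pi(N)}\sum_{z\in\Zb^2}\sum_e\psi(z/N)\one_{E_e(z)},\qquad
Y_{N,\eps}:=\frac1{N^2p_\Delta(N)}\sum_{z\in\Zb^2}\psi(z/N)\one_{E_\Delta(z)},
\]
where $e$ runs over the four edge sources.

\subsection{Comparison between length and area}

\begin{prop}\label{prop:L1}
We have $\limsup_{N\to\infty}\Eb|X_N-Y_{N,\eps}|\le C\eps^c$.
\end{prop}

\begin{proof}
Fix $e$, and abbreviate $\pi=\pi(N)$ and $p=p_\Delta(N)$. Let
\[
g(z):=p\,\one_{E_e(z)}-\pi\,\one_{E_\Delta(z)}.
\]
It suffices to show that $\Eb|\sum_z\psi(z/N)g(z)|\le C\eps^cN^2\pi p$. We use bottlenecks $\Bot_r(z)$ centered at every $z$, with independent auxiliary uniform variables. For a given scale, let $I_z,M_z,O_z$ be the three families at $z$.

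\medskip\noindent\textbf{Step 1: factorization.} Let $W_r(z)$ be the event that, in $O_z$, no circuit surrounds $z$ and the neck is connected to a circuit surrounding $Nw$. We claim that
\begin{equation}\label{eq:Efact}
E_\sigma(z)\cap\Bot_r(z)=\In_\sigma\cap W_r(z)\cap\Bot_r(z),\qquad\sigma\in\{e,\Delta\},\ r\in\Rc.
\end{equation}
This follows from Lemma~\ref{lem:factor}(i)--(iii), once we check that the cluster of the neck is outermost on the right-hand event. A circuit of another cluster surrounding it would be an outer arc, in the terminology of the proof of that lemma. It would then be a circuit of $O_z$ surrounding $z$, which $W_r(z)$ excludes.

\medskip\noindent\textbf{Step 2: exchange of the insides.} Take an independent reference soup, and mark its events and its expectation with primes. Then
\[
g(z)=\Eb'\big[\one_{E_e(z)}\one_{A'_\Delta(N)}-\one_{E_\Delta(z)}\one_{A'_e(N)}\big].
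\]
Split this according to the smallest $r\in\Rc$ for which both $\Bot_r(z)$ and $\Bot'_r$ hold, and write
\[
g(z)=\sum_{r\in\Rc}g_r(z)+g_\infty(z),
\]
where $g_\infty$ corresponds to the absence of such a scale. By \eqref{eq:EA} and Proposition~\ref{prop:common},
\begin{equation}\label{eq:rem}
\Eb|g_\infty(z)|\le C\eps^c\pi p .
\end{equation}

Fix $r\in\Rc$. Translate $I_z$ to the origin, and regard the uniform variables of the smaller scales as part of $I_z$ and $I'$. Then $I_z$ and $I'$ are independent and have the same law. On $\Bot_r(z)$, only loops of $I_z$ enter $B_r(z)$. Hence, on $\Bot_r(z)\cap\Bot'_r$, the indicator that no smaller scale of $\Rc$ carries a common bottleneck is a symmetric function $h_r(I_z,I')$. By \eqref{eq:Efact}, \eqref{eq:ref} and \eqref{eq:split},
\[
g_r(z)=u_r\,\one_{\Bot_r(z)}\one_{W_r(z)}\,\varphi_r(I_z),
\]
where
\[
\varphi_r(I):=\Eb'\Big[\big(\one_{\In_e}(I)\one_{\In_\Delta}(I')-\one_{\In_\Delta}(I)\one_{\In_e}(I')\big)h_r(I,I')\Big].
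\]
The integrand is antisymmetric in $(I,I')$, so $\Eb\varphi_r(I_z)=0$. Since $\varphi_r$ vanishes off $\In$, \eqref{eq:split} gives
\begin{equation}\label{eq:centered}
\Eb[g_r(z)\mid O_z]=0 .
\end{equation}

\medskip\noindent\textbf{Step 3: orthogonality.} Let $\|z-z'\|>40r$. The event $\Bot_r(z')$ and the family $I_{z'}$ do not involve $I_z$ or $M_z$. On $\Bot_r(z)$, deleting $I_z\cup M_z$ does not affect $W_r(z')$ either. Indeed, apply Lemma~\ref{lem:factor}(i) at $z$ to the configuration $O_{z'}$. Changing a closed path inside $B_{16r}(z)$ does not change its winding numbers around $z'$ and $Nw$.

Thus, on $\Bot_r(z)$, the variable $g_r(z')$ is a function of $O_z$ and of the uniform variables at $z'$. As $g_r(z)$ vanishes off $\Bot_r(z)$, \eqref{eq:centered} implies that $\Eb[g_r(z)g_r(z')]=0$.

For the other pairs we use $|g_r(z)|\le p\one_{E_e(z)}+\pi$. By \eqref{eq:onept}, \eqref{eq:twopt} and Proposition~\ref{prop:two}(i),
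\begin{align*}
\Eb\Big[\Big(\frac{1}{N^2\pi p}\sum_z\psi(z/N)g_r(z)\Big)^2\Big]
&\le\frac C{N^2}\sum_{\|v\|\le40r}\Big[\Big(\frac N{1+\|v\|}\Big)^{8/5}+\eps^{-4/3}\Big]\\
&\le C\big[(r/N)^{2/5}+(r/N)^2\eps^{-4/3}\big]\le C\eps^{1/3},
\end{align*}
since $r\le\eps^{9/10}N$. Take square roots, sum over the $O(\log(1/\eps))$ scales and add \eqref{eq:rem}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:om}}

Let $\eps$ run through negative powers of $2$, and set $\lambda_{N,\eps}:=\eps^{2-d}/p_\Delta(N)$. These numbers do not depend on $(D,w,\psi)$, and they are bounded above by Proposition~\ref{prop:two}(i). Under the coupling,
\[
N^{-2}\sum_z\psi(z/N)\one_{E_\Delta(z)}\longrightarrow\int\psi(y)\one\{\dist(y,\gamma^w)\le\eps\}\,dy
\]
in probability, because the set of points at distance exactly $\eps$ from a compact set has zero area. By Proposition~\ref{prop:L1} and \eqref{eq:mink}, for every $\delta>0$,
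\begin{equation}\label{eq:double}
\lim_{\eps\to0}\limsup_{N\to\infty}\Pb\big(|X_N-\lambda_{N,\eps}\,\nu^w(\psi)|>\delta\big)=0 .
\end{equation}
Applied to one triple $(D,w,\psi)$ with $\Pb(\nu^w(\psi)>0)>0$, this shows that $\limsup_N|\lambda_{N,\eps}-\lambda_{N,\eps'}|\to0$ as $\eps,\eps'\to0$. A diagonal choice gives bounded positive numbers $\lambda_N$ such that $\limsup_N|\lambda_N-\lambda_{N,\eps}|\to0$ as $\eps\to0$. Then, for every triple $(D,w,\psi)$,
\begin{equation}\label{eq:XN}
X_N-\lambda_N\,\nu^w(\psi)\to0\quad\text{in probability}.
\end{equation}

We next bound $\lambda_N$ from below. Take $D=B_{100}$, $w=50$, and a nonzero $\psi\ge0$ supported in $B_1$. Let $r$ be the largest scale not exceeding $N$. For $z\in B_N$, plant in $O_z$ a neck, and a loop in $z+\{\re y>14r\}$ that crosses the neck and surrounds $Nw$. As in \eqref{eq:Efact}, this gives $\Pb(E_e(z))\ge c\,s_e(r)\ge c\pi(N)$. Hence $\Eb X_N\ge c$, whereas $\Eb X_N^2\le C$ by \eqref{eq:twopt}. So $X_N$ cannot tend to $0$ in probability along a subsequence, and \eqref{eq:XN} forces $\liminf\lambda_N>0$. In particular,
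\begin{equation}\label{eq:pdisk}
p_\Delta(N)\asymp\eps^{2-d}.
\end{equation}

Define
\[
a_N:=4\lambda_NN^2\pi(N).
\]
Then \eqref{eq:XN} says that $\nu_N^w(\psi)\to\nu^w(\psi)$ in probability. Since $\gamma_N^w$ converges to a compact subset of $D\setminus\{w\}$, this gives weak convergence in probability.

Finally, the pairs $(D,tN)$ and $(tD,N)$ define the same lattice domain. Let $L$ be the number of steps of the frontier around $tNw$. Then $L/a_{tN}$ converges in law to the total mass of $\nu^w$, and $L/a_N$ converges in law to $t^d$ times this mass. The mass is positive and finite, so $a_{tN}/a_N\to t^d$. It follows that $\pi(N)=N^{d-2+o(1)}$.\qed

\section{Convergence under natural parametrization}\label{sec:conv}

Fix a sequence $N\to\infty$ and a countable dense set $\mathcal W\subset D$. By Theorem~\ref{thm:lupu} and Skorokhod's representation theorem, we can couple the soups with $\Gamma$ so that, almost surely, $\gamma_N^w\to\gamma^w$ in the Hausdorff metric for all $w\in\mathcal W$. We show that $\Gamma_N\to\Gamma$ in probability.

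\subsection{Convergence under reparametrization}

\begin{prop}\label{prop:curve}
For $w\in\mathcal W$, the uniform distance modulo reparametrization between $\gamma_N^w$ and $\gamma^w$ tends to $0$ in probability.
\end{prop}

\begin{proof}
Drop $w$ from the notation, and parametrize all loops by $\Rb/\Zb$. Let $P$ be a continuous retraction of a neighborhood of the Jordan curve $\gamma$ onto $\gamma$. Then $P\circ\gamma_N-\gamma_N\to0$ uniformly. Write $P\circ\gamma_N=\gamma\circ f_N$ with $f_N:\Rb\to\Rb$ continuous. Both loops wind once around $w$, so $f_N(t+1)=f_N(t)+1$. It suffices to show that
\[
\beta_N:=\sup_{s<t}\big(f_N(s)-f_N(t)\big)\to0\quad\text{in probability},
\]
since $f_N$ is then uniformly close to an increasing homeomorphism.

Suppose that $\beta_N\ge\beta$ for a fixed $\beta\in(0,1/2)$. Modulo $1$, there is an interval $\mathcal J$, from a finite list depending only on $\beta$, that $f_N$ crosses downwards. It also crosses $\mathcal J$ upwards. Minimal time intervals for these two crossings have disjoint interiors modulo $1$. In each of them, $\gamma_N$ goes from near one end of $\gamma(\mathcal J)$ to near the other, and passes within $o(1)$ of every point of $\gamma(\mathcal J)$.

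Let $\mathcal J'$ be the middle third of $\mathcal J$, and suppose that $z/N$ is within Euclidean distance $\eps/2$ of $\gamma(\mathcal J')$. If $\eps$ is small and $N$ is large, depending on $\gamma$, then $E_\Delta(z)$ holds. Moreover, for every $r\in\Rc$, the frontier makes two excursions from $\partial B_{19r}(z)$ to $B_r(z)$. By Lemma~\ref{lem:factor}(iv), there is no bottleneck around $z$ at any scale of $\Rc$. Since $\nu_\gamma$ has full support, the number of these $z$ is at least $c(\gamma,\beta)N^2\eps^{2-d}$, with $c(\gamma,\beta)>0$ almost surely.

On the other hand, let $K\subset D\setminus\{w\}$ be compact. By \eqref{eq:single} and \eqref{eq:pdisk}, the expected number of $z\in NK$ with $E_\Delta(z)$ and with no such bottleneck is at most $C_K\eps^cN^2\eps^{2-d}$. Apply Markov's inequality, let $N\to\infty$ and $\eps\to0$, and then let $K$ exhaust $D\setminus\{w\}$. This shows that $\Pb(\beta_N\ge\beta)\to0$.
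\end{proof}

\subsection{Proof of Theorem \ref{thm:np}}

\paragraph{A single loop.} Let $w\in\mathcal W$. From any subsequence, extract a further one along which Theorem~\ref{thm:om} and Proposition~\ref{prop:curve} hold almost surely. Parametrize the loops by $\Rb/\Zb$ so that $\gamma^w_N\to\gamma^w$ uniformly. Let $m_N$ be the measure on $\Rb/\Zb$ that records the time of $\gamma_N^w$ when each edge takes time $1/a_N$. Every weak limit of $m_N$ is mapped to $\nu^w$ by the injective map $\gamma^w$. Hence $m_N$ converges to the pullback of $\nu^w$, which is non-atomic and has full support. The distribution functions therefore converge uniformly to a continuous, strictly increasing function. It follows that
\begin{equation}\label{eq:oneloop}
\rho(\gamma_N^w,\gamma^w)\to0\quad\text{in probability}.
\end{equation}

\paragraph{Small loops.} Consider the frontiers of outermost clusters whose unscaled diameter lies in $[s,2s)$. Put $t=1+\|z-z'\|$ and $d_z=1+\dist(z,N\partial D)$. By Proposition~\ref{prop:two}, the expected sum of the squares of their lengths is at most a constant times
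\[
\sum_{\|z-z'\|\le2s}\pi(t\wedge d_z)\,\pi(t\wedge d_{z'})
\le C\pi(N)^2N^{8/5}\sum_{\|z-z'\|\le2s}\big(t^{-4/5}+d_z^{-4/5}\big)\big(t^{-4/5}+d_{z'}^{-4/5}\big),
\]
where $z,z'\in ND$. Since $\partial D$ is piecewise $C^1$, the sum of $d_z^{-4/5}$ over any square of radius $u\ge1$ is $O(u^{6/5})$. So the last sum is $O(N^2s^{2/5}+N^{6/5}s^{6/5})$, and the whole expression is $O(a_N^2(s/N)^{2/5})$. Summing over dyadic $s$, we find
\begin{equation}\label{eq:smallloops}
\Pb\big(\text{some loop of $\Gamma_N$ has diameter at most $\delta'$ and duration greater than }\delta\big)\le C\delta^{-2}(\delta')^{2/5}.
\end{equation}
By \eqref{eq:oneloop}, the same bound holds for $\Gamma$, with another constant.

\paragraph{The matching.} Fix $\delta>0$, and take $\delta'<\delta$ so that the bound in \eqref{eq:smallloops} is small. By Lemma~\ref{lem:small}(ii), for small $\eta$, with high probability every cluster of diameter greater than $\delta'N$ contains a loop of the soup of diameter greater than $\eta N$. A Brownian loop has nonzero winding number around some open set. Hence, for a large finite set $\mathcal W_0\subset\mathcal W$, with high probability every loop of $\Gamma_N$ of diameter greater than $\delta'$ surrounds a point of $\mathcal W_0$. The same holds for $\Gamma$ by Theorem~\ref{thm:cle}.

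For $w,w'\in\mathcal W_0$ and large $N$, Hausdorff convergence implies that $\gamma_N^w=\gamma_N^{w'}$ if and only if $\gamma^w=\gamma^{w'}$. We can thus match $\gamma_N^w$ with $\gamma^w$ for $w\in\mathcal W_0$. By \eqref{eq:oneloop} and \eqref{eq:smallloops}, the distance between $\Gamma_N$ and $\Gamma$ is at most $\delta$ with high probability. The statement about $a_{tN}/a_N$ was proved in Section~\ref{sec:occ}.\qed

\appendix

\section{Proof of Proposition \ref{prop:surgery}(i)}

Let $Z:=\ol{\Ac(3r,17r)}$. The surgery will take place in a thin neighborhood of $Z$. We need three notions.
\begin{itemize}
\item A \emph{$\delta$-strand} is an excursion of a loop from $Z$ that reaches distance $\delta r$ from $Z$. It is \emph{inner} if its endpoints lie on $\partial B_{3r}$, and \emph{outer} if they lie on $\partial B_{17r}$.
\item An \emph{$(\alpha,\eta)$-tangency} is a subpath of a piece that avoids $Z$ and is split, by a point within $\eta r$ of $Z$, into two parts of diameter at least $\alpha r$ each.
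\item Consider the pieces that avoid $Z$, together with the loops of diameter at most $\eta r$ that meet $Z$. Let $T(\alpha,\eta)$ be the event that no path of diameter at least $\alpha r$ that is open in this family comes within $\eta r$ of $Z$.
\end{itemize}
We will choose small constants $\delta,\zeta,\alpha,\eta$ in this order, each less than a quarter of the previous one. Call the scale \emph{good} if the following hold.
\begin{itemize}
\item[(G1)] $T(1/2,2\delta)$ occurs.
\item[(G2)] The endpoints of the $\delta$-strands, counted with multiplicity, are at mutual distance at least $100\zeta r$.
\item[(G3)] There is no $(\zeta/2,2\alpha)$-tangency.
\item[(G4)] If the loops of diameter at most $\eta r$ that meet $Z$ are resampled, then $T(\alpha,\eta)$ has conditional probability at least $1/2$.
\end{itemize}
These conditions depend only on the pieces. Let $\Bad_r$ be the event that the scale is not good and that no piece contains a circuit around $B_r$.

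\medskip\noindent\textbf{Step 1: removing the boundary condition.} Condition on $\Gc_{40r}$ and on the pairs of endpoints of the excursions into $B_{40r}$. Condition also on which excursions hit $\partial B_{20r}$, and on their first hitting points. Let $n$ be the number of these excursions. From its hitting point $x$, each of them is an $h$-transform of simple random walk, where $h(y)$ is the probability of leaving $B_{40r}$ at the prescribed point when starting from $y$.

By the Harnack inequality, $h\asymp h(x)$ on $\ol B_{30r}$. So each of the $n$ excursions independently has probability at least $c$ of containing a circuit around $B_r$ within a single piece. Hence $\Bad_r$ has conditional probability at most $(1-c)^n$. This is at most $q$ when $n$ exceeds some $n_0$.

Let $n\le n_0$. The pieces of an excursion are determined by its part from $x$ to its last visit to $\ol B_{20r}$. This part has bounded density with respect to the same part of a simple random walk killed on $\partial B_{40r}$. Indeed, from its last point, the probability of leaving at the prescribed point without returning to $\ol B_{20r}$ is at most $Ch(x)$ times the probability of reaching $\partial B_{30r}$ without returning. The latter is comparable to the probability of reaching $\partial B_{40r}$ without returning.

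It therefore suffices to consider the soup in $B_{40r}$ together with $n\le n_0$ independent simple random walks started on $\partial B_{20r}$ and killed on $\partial B_{40r}$. We show that, for this configuration, the probability of not being good can be made arbitrarily small.

\medskip\noindent\textbf{Step 2: macroscopic paths.} After scaling, the walks and the loops above any fixed diameter converge to finitely many Brownian paths and loops. By compactness, the conclusions below are uniform in the starting points. A Brownian path immediately enters both sides of the boundary of a square at its first hitting time after any rational time. So, almost surely, no subpath touches $\partial Z$ at an interior time without entering the interior of $Z$. Consequently, for fixed $\alpha$, the probability of an $(\alpha,\eta)$-tangency tends to $0$ as $r\to\infty$ and then $\eta\to0$.

It also follows that the endpoints of the $\delta$-strands converge to endpoints of Brownian excursions from $Z$. These are almost surely distinct, because points are polar and no excursion starts at the time at which another one ends. Hence, for fixed $\delta$, (G2) holds with probability close to $1$ if $\zeta$ is small and $r$ is large.

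\medskip\noindent\textbf{Step 3: the event $T$.} We claim that, for fixed $\alpha$, $\Pb(T(\alpha,\eta)^c)\to0$ as $r\to\infty$ and then $\eta\to0$. Choose $\beta_0\in(0,1/10)$ so that a $(1/10,\beta_0)$-tangency is unlikely. If there is none, every piece that avoids $Z$ and comes within $\beta_0r$ of $Z$ is a loop of diameter at most $r/2$. Put $\alpha'=\min(\alpha,\beta_0)/4$. A path that violates $T(\alpha,\eta)$ then has a subpath of diameter $\alpha'r$ that comes within $\eta r$ of $Z$ and uses only loops of diameter at most $r/2$.

Fix $\beta<\alpha'/2$. By Lemma~\ref{lem:small}(ii), for small $\eta$, with high probability the loops of diameter at most $\eta r$ form no path of diameter $\beta r$ in $Z$. Then the subpath does not go deeper than $\beta r$ into $Z$. So the loops that it uses all lie in $B_{(3+2\beta)r}$, or all lie in $\Ac(r',2r')$ with $r'=(17-2\beta)r$. In the second case they lie in the intersection of this annulus with one of the four coordinate half-planes.

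In each case we have found an open path of diameter $\alpha'r$, in the soup of a dilate of one of five fixed polygonal Jordan domains, that comes within $3\beta r$ of the boundary. By Lemma~\ref{lem:small}(iii), this is unlikely for small $\beta$. The claim follows.

Now choose $\delta$ for (G1) by Step 3, then $\zeta$ and $\alpha$ for (G2) and (G3) by Step 2. Finally, (G4) fails with probability at most $2\Pb(T(\alpha,\eta)^c)$, so Step 3 provides $\eta$.\qed

\section{Proof of Proposition \ref{prop:surgery}(ii)}

We write strand for $\delta$-strand. The \emph{frozen configuration} consists of the loops that avoid $Z$ and the multiset of strands. Let $\Fc$ be generated by it and by the variables $U_{r'}$ with $r'\neq r$. Then $F\in\Fc$, and (G2)--(G4) are $\Fc$-measurable.

\medskip\noindent\textbf{Step 1: the frozen parts of the arms.} Let $\mathcal K\in\Fc$ be the event that (G2)--(G4) hold and that the frozen configuration has the following two properties.
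\begin{itemize}
\item[(a)] It contains an arm from $\sigma$ to an inner strand, and an open path from an outer strand to $\partial B_R$.
\item[(b)] It is avoided by a simple curve $\xi^-\subset\ol B_{3r}$ from the center $x_0$ of a face of $\sigma$ to $\partial B_{3r}$, and by a simple curve $\xi^+\subset\ol B_R\setminus B_{17r}$ from $\partial B_{17r}$ to $\partial B_R$.
\end{itemize}
We claim that $A_\sigma(R)\cap\Bad_r^c\subseteq\mathcal K$. On $A_\sigma(R)$ no piece surrounds $B_r$, so the scale is good. The first and last parts of a vacant curve give (b). The arm, up to the first time that it comes within $2\delta r$ of $Z$, lies in the frozen configuration. By (G1), it must meet a strand before that time. The same holds for the part of the arm after the last such time. This gives (a).

It therefore suffices to prove that
\begin{equation}\label{eq:goal}
\Pb\big(A_\sigma(R)\cap\Bot_r\mid\Fc\big)\ge c\quad\text{on }\mathcal K,
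\end{equation}
where constants may now depend on $\delta,\zeta,\alpha,\eta$.

\medskip\noindent\textbf{Step 2: the slit.} The endpoints of the inner strands cut $\partial B_{3r}$ into arcs. Let $y^-$ be the midpoint of the arc on which $\xi^-$ ends. Define $y^+\in\partial B_{17r}$ in the same way from $\xi^+$ and the outer strands.

Draw a slit across $\Ac((3-\zeta)r,(17+\zeta)r)$ as follows. It runs along the ray from $0$ through $y^-$ up to $\partial B_{3.5r}$, along this square to the negative real axis, and along the axis to $\partial B_{16.5r}$. It then follows that square to the ray through $y^+$, and leaves along this ray. By (G2), the slit is at distance at least $10\zeta r$ from all the endpoints of strands. Let $\Omega$ be the set of points of $\Ac((3-\eta)r,(17+\eta)r)$ at distance more than $\zeta r$ from the slit. All stalks and necks lie in $\Omega$.

\medskip\noindent\textbf{Step 3: a completion of positive probability.} Given $\Fc$, the strands are joined into loops according to \eqref{eq:perm}, by paths that stay at distance less than $\delta r$ from $Z$. Independently, the loops that meet $Z$ and contain no strand form a Poisson process. We impose the following conditions.
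\begin{itemize}
\item The permutation $\tau$ is the identity, so each strand is closed into its own loop.
\item The closing path of each inner strand lies in $\Omega\cap B_{6r}$ and contains a top-to-bottom crossing of $[4.5r,5.5r]\times[-2r,2r]$.
\item The closing path of each outer strand lies in $\Omega\setminus\ol B_{14r}$ and contains a top-to-bottom crossing of $[14.5r,15.5r]\times[-2r,2r]$.
\item The Poisson process contains one stalk, one neck, and no other loop of diameter greater than $\eta r$. The events $T(\alpha,\eta)$, $T_1$, $T_2$, $\{\Pb(T_1\mid I)\ge3/4\}$ and $\{\Pb(T_2\mid O)\ge3/4\}$ hold, and $U_r\le1/2$.
\end{itemize}

By (G2), the number of strands is bounded, and the Green's function of $B_{18r}$ between any two endpoints is bounded. So the total weight of all choices of $\tau$ and of the connecting paths is bounded above. The admissible closing paths of a given strand have total weight bounded below. Indeed, with probability bounded below, a simple random walk from the end of the strand makes the required crossing inside the allowed region and then arrives within $\eta r/8$ of the start $v$ of the strand. From there, the Green's function of $B_{\eta r/2}(v)$ at $v$ is bounded below. Thus the first three conditions together have conditional probability at least $c$. So does the fourth, by (G4) and planting.

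These conditions imply $\Bot_r$. Every inner closing path meets the stalk and every outer closing path meets the neck. By (a), $\sigma$ then has an arm to $\partial B_R$. It remains to show that no open circuit in $\ol B_R$ surrounds $x_0$.

\medskip\noindent\textbf{Step 4: no circuit is created.} Let $\Theta^-$, $\Theta^0$ and $\Theta^+$ be continuous branches of $\arg(\,\cdot-x_0)$ on $\ol B_{3r}\setminus\xi^-$, on the slit annulus of Step 2, and on $(\ol B_R\setminus B_{17r})\setminus\xi^+$ respectively. The complement in $\partial B_{3r}$ of the open arc containing $y^-$ is connected, and it avoids both $\xi^-$ and the slit. After adding a multiple of $2\pi$ to $\Theta^-$, we therefore have $\Theta^-=\Theta^0$ at all endpoints of inner strands. Likewise we arrange that $\Theta^+=\Theta^0$ at all endpoints of outer strands.

By (G3), a point of a strand within $2\alpha r$ of $Z$ is joined to an endpoint by a part of the strand of diameter less than $\zeta r$. This part is at distance at least $9\zeta r$ from the slit. Hence $\Theta^\pm=\Theta^0$ at every such point.

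Let $S$ be the union of the strands, the closing paths, the stalk and the neck, intersected with $\ol B_R$. Define $\Theta=\Theta^-$ on inner strands, $\Theta=\Theta^+$ on outer strands, and $\Theta=\Theta^0$ on the rest of $S$. By the previous paragraph, $\Theta$ is a continuous branch of the argument on $S$. Moreover, all points of $S$ within $2\alpha r$ of $Z$ are at distance more than $\zeta r$ from the slit, and $\Theta=\Theta^0$ there.

Cut an open circuit in $\ol B_R$ into parts contained in $S$ and arcs with ends on $S$ that are open in the other loops. These other loops are the loops that avoid $Z$ and loops of diameter at most $\eta r$ that meet $Z$. There are two cases for an arc.
\begin{itemize}
\item The arc stays at distance more than $\eta r$ from $Z$. Then it lies in the frozen configuration, so it avoids $\xi^\pm$, and its ends are on strands. The change of argument along it is the increment of $\Theta^-$ or of $\Theta^+$.
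\item The arc comes within $\eta r$ of $Z$. By $T(\alpha,\eta)$, its diameter is less than $\alpha r$. So its ends are within $2\alpha r$ of $Z$, and it avoids the slit. The change of argument along it is the increment of $\Theta^0$.
\end{itemize}
In both cases the change of argument equals the increment of $\Theta$. The circuit therefore has winding number $0$ around $x_0$. If a circuit does not meet $S$, the same two cases show that it lies in the frozen configuration, or has diameter less than $\alpha r$ and lies near $Z$. Again it does not surround $x_0$. This proves \eqref{eq:goal}.\qed

\end{document}
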